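# Incomplete Propagator Factorization for Subpolynomial-Time Simulation of Quantum Lattice Dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local expectation values of a quantum system on $\mathbb Z^d$ at time $t$ can be computed classically to accuracy $\varepsilon$, but for $d\ge2$ the best runtime bounds known to us are powers of $1/\varepsilon$ whose exponent grows with $t$. We factor the propagator into exponentially localized unitaries, truncate these as in an incomplete $LDL^T$ factorization, and sum the resulting error series by dissection. For every fixed $t$, this gives a deterministic algorithm with runtime $\exp\bigl(O\bigl((\log\frac1\varepsilon\,\log\log\frac1\varepsilon)^{d/(d+1)}\bigr)\bigr)=\varepsilon^{-o(1)}$. The exponent $d/(d+1)$ is optimal under the exponential time hypothesis. Under the quantum version of this hypothesis, it is optimal for quantum algorithms as well.

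## 1. Introduction

One of the basic tasks proposed for quantum simulators is to predict how a local quantity evolves after a quench. To be precise, let $\Lambda\subset\mathbb Z^d$ be a set of $n$ sites, each carrying the Hilbert space $\mathbb C^q$. We wish to compute

$$f(t):=\operatorname{Tr}\bigl(\rho\,e^{itH}\,O\,e^{-itH}\bigr),\qquad H=\sum_{x\in\Lambda}h_x,\qquad \rho=\bigotimes_{x\in\Lambda}\rho_x,$$

up to an additive error $\varepsilon$. Here the $\rho_x$ are density matrices, $h_x$ is Hermitian and acts on the sites within distance one of $x$, and $O$ acts on the sites within distance one of the origin. Distances are measured in the maximum norm $|\cdot|$, and $\|h_x\|,\|O\|\le1$. Any finite-range model takes this form after grouping sites and rescaling time.

We regard $d$ and $q$ as constants and write

$$p:=\log(1/\varepsilon)\ge3.$$

The time $t\ge0$ and the real and imaginary parts of all matrix entries are rationals of at most $B$ bits, to which the algorithm has random access.

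### 1.1. Simulation algorithms

The simplest way to remove the dependence on $n$ is to simulate only a ball of radius $O(t+p)$, which suffices by the Lieb–Robinson bound [LR72]. For $d\ge2$, the cost of doing so is superpolynomial in $1/\varepsilon$. A quantum computer needs only $\varepsilon^{-1}\operatorname{poly}(t,p)$ gates [HHKL18, BHMT02], and the dependence on $\varepsilon$ has been proposed as a measure of quantum advantage in the thermodynamic limit [TFC24].

Wild and Alhambra [WA23] reduced the classical cost at fixed $t$ to a power of $1/\varepsilon$, with an exponent that is exponential in $t$. McDonough, Yin, Lucas and Zhang [MYLZ25] improved this to $\varepsilon^{-O(t^{d-1})}$ for small $\varepsilon$, and they described a protocol which they consider likely to saturate this bound. Subpolynomial cost has, to our knowledge, been achieved only for $d=1$ [KAA21].

These results leave open whether a power of $1/\varepsilon$ is necessary in two or more dimensions, and what the true dependence on $\varepsilon$ is.

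| Method | Dimension | Logarithm of runtime |
|---|---|---|
| Light cone [LR72] | any | $O((t+p)^d)$ |
| Cluster expansion [WA23] | any | $e^{O(t)}\,O(p)$ |
| Volume tails [MYLZ25] | any | $O(t^{d-1}p)$ for large $p$ |
| Matrix product operators [KAA21] | $1$ | $\tilde O(t+\sqrt{tp})$ |
| Theorem 4.1 | any | $O\bigl(\tau^d+(\tau^dp)^{d/(d+1)}\bigr)$ |

*Table 1. Classical cost of computing $f(t)$ for $t\ge1$, with $\tau=t+(\log p)^{1/d}$.*

### 1.2. Contributions

Section 2 writes $e^{-itH}$ as a product of factors which resemble the columns of a triangular factorization, and Section 3 shows that these factors are exponentially localized. Section 4 truncates the factors and then corrects the truncation error to high order, which gives the last row of Table 1. Section 5 proves that the exponent $d/(d+1)$ is conditionally optimal. Together, these results determine the dependence on $\varepsilon$ at fixed time, up to lower-order factors in the exponent. Section 6 discusses what remains open.

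### 1.3. Related work

Our approach is modelled on Etter's incomplete selected inversion [Ett20]. Etter observes that the triangular factors of a sparse matrix $A$ are localized because they are determined by leading submatrices, which obey the same decay estimate as $A$. He truncates the factors, views the result as the exact factorization of a matrix $A+E$ with $E$ sparse, and expands in $E$. We do the same with partial sums of $H$ in place of leading submatrices. The size of $E$ is left as a conjecture in [Ett20], since each step of its recursion loses a constant factor. We meet the same recursion, but our ordering gives it bounded depth.

Several other ingredients have precedents.

- The truncated factors are a version of the block decompositions in [Osb06, HHKL18]. There the blocks grow with $p$ until the error is negligible. Ours have side $O(\tau)$, and the error is computed.
- The shifted separators of Section 4.3 come from [HM85, Bak94].
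- The observation that a low-degree polynomial in local terms has low degree across one of many cuts is due to [AKLV13], and it underlies [KAA21].
- Expanding operators across a cut is known as circuit cutting [PHOW20], and extrapolation in the time step appears e.g. in [LKW19].
- The lower bound uses Feynman's Hamiltonian computer [Fey85].

## 2. Review of exact propagation

This section introduces the exact factorization in Section 2.1 and recalls the Dyson series in Section 2.2.

### 2.1. Factorization of the propagator

**Definition 2.1.** The following notation is used in Sections 2–4.

- $c\ge1$ is an integer. The *block* $b\in\mathbb Z^d$ consists of the sites in $cb+\{0,\dots,c-1\}^d$, and $H_b$ is the sum of the $h_x$ over these sites.
- An operator has *range $r$ about $b$* if it acts only on blocks $b'$ with $|b'-b|\le r$. Thus $H_b$ has range $1$ about $b$, and $\|H_b\|\le c^d$.
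- The *colour* $\kappa(b)\in\{1,\dots,K\}$, $K:=5^d$, enumerates the residue class of $b$ modulo $5$.
- The order $\prec$ sorts blocks by colour and breaks ties lexicographically. Sums and products run over the nonempty blocks, and products are arranged in increasing order from left to right.
- $R:=2+8K$ and $\Delta:=(4R+1)^d$. The letter $C$ denotes constants which depend only on $d$.

**Theorem 2.2.** *Let $H_{\prec b}:=\sum_{b'\prec b}H_{b'}$ and $L_b(s):=e^{isH_{\prec b}}\,e^{-is(H_{\prec b}+H_b)}$. Then*

$$e^{-isH}=\prod_bL_b(s),\qquad iL_b'(s)=e^{isH_{\prec b}}\,H_b\,e^{-isH_{\prec b}}\,L_b(s).$$

*Proof.* The product telescopes, and the second formula follows by differentiation. ∎

Like a column of a triangular factor, $L_b$ depends only on the term being eliminated and on those eliminated before it.

### 2.2. Dyson series

Given operators $F_b(s)$ depending continuously on $s\in[0,t]$, we set $F:=\sum_bF_b$, $\mathcal F(s):=i[F(s),\,\cdot\,]$ and

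$$\mu_m(F,X):=\int_{0\le s_1\le\dots\le s_m\le t}\operatorname{Tr}\bigl(\rho\,\mathcal F(s_1)\cdots\mathcal F(s_m)X\bigr)\,ds .$$

**Lemma 2.3.** *Suppose that $X$ has range $R$ about $0$, that each $F_b(s)$ has range $R$ about $b$, and that $\|F_b(s)\|\le\theta$. Then*

$$|\mu_m(F,X)|\le(2\Delta\theta t)^m\,\|X\|,$$

*and $\mu_m$ depends only on the $F_b$ with $|b|\le2Rm$. If $F$ is Hermitian and $iW'=FW$, $W(0)=I$, then*

$$\operatorname{Tr}\bigl(\rho\,W(t)^\dagger XW(t)\bigr)=\sum_{m\ge0}\mu_m(F,X).$$

*Proof.* The commutator $[F_{b_1},[\dots,[F_{b_m},X]\dots]]$ vanishes unless each $b_j$ is within distance $2R$ of one of $0,b_{j+1},\dots,b_m$. This leaves at most $m!\,\Delta^m$ sequences, all with $|b_j|\le2Rm$. Each commutator has norm at most $(2\theta)^m\|X\|$, and the domain of integration has volume $t^m/m!$.

The map $\mathcal W(s):X\mapsto W(s)^\dagger XW(s)$ satisfies $\mathcal W'=\mathcal W\mathcal F$. Picard iteration converges in finite dimensions and yields the series. ∎

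The same proof applies if the $m$ commutators use different families of operators with bounds $\theta_1,\dots,\theta_m$. The factor $\theta^m$ then becomes $\theta_1\cdots\theta_m$.

## 3. Exponential localization

We deduce the localization of the factors $L_b$ from that of evolved observables.

### 3.1. Localization of observables

**Theorem 3.1** (Lieb–Robinson bound [LR72, NS06]). *There are constants $C,v\ge1$, depending only on $d$, such that for every $S\subset\Lambda$, $A=\sum_{z\in S}h_z$, $x,y\in\Lambda$ and $s\ge0$,*

$$\bigl\|[e^{isA}h_xe^{-isA},\,h_y]\bigr\|\le C\,e^{vs-|x-y|}.$$

The constants are uniform in $S$ because every partial sum of $H$ satisfies the same hypotheses as $H$. This uniformity takes the place of the assumption on leading submatrices in [Ett20].

### 3.2. Localization of the factors

**Definition 3.2.** We set

$$A_b:=\sum_{b'\prec b,\ |b'-b|\le1}H_{b'},\qquad \tilde L_b(s):=e^{isA_b}e^{-is(A_b+H_b)},\qquad G_b(s):=e^{isA_b}H_b\,e^{-isA_b}.$$

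These operators have range $2$ about $b$, and $i\tilde L_b'=G_b\tilde L_b$. Distinct blocks of the same colour are at distance at least $5$. Hence their factors $\tilde L_b$ have disjoint supports, and $A_b$ involves only colours smaller than $\kappa(b)$.

**Theorem 3.3.** *For $0\le s\le t$, we have $\|L_b(s)-\tilde L_b(s)\|\le C\,t^2c^{2d}e^{vt-c}$.*

This is a consequence of the next lemma, which also allows for errors made earlier in the factorization.

**Lemma 3.4.** *Let $S$ be either $\{b':b'\prec b\}$ or $\{b':\kappa(b')<\kappa(b)\}$. For $b'\in S$, let $X_{b'}(s)$ be continuous and Hermitian, with range $R$ about $b'$ and norm at most $\eta$ on $[0,t]$. If*

$$iY'=\sum_{b'\in S}(H_{b'}+X_{b'})\,Y,\qquad Y(0)=I,$$

*then for $0\le s\le t$,*

$$\|Y(s)^\dagger H_bY(s)-G_b(s)\|\le C\,t\,\bigl(c^{2d}e^{vt-c}+c^d\eta\bigr).$$

*Proof.* The function $\Phi(u):=Y(u)^\dagger G_b(s-u)Y(u)$ satisfies $\Phi(0)=G_b(s)$ and $\Phi(s)=Y(s)^\dagger H_bY(s)$. For either choice of $S$, the terms $H_{b'}$ with $b'\in S$ and $|b'-b|\le1$ add up to $A_b$. They therefore cancel in the derivative, and

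$$\|\Phi'(u)\|\le\sum_{b'\in S,\ |b'-b|\ge2}\bigl\|[H_{b'},G_b(s-u)]\bigr\|+\sum_{b'\in S}\bigl\|[X_{b'}(u),G_b(s-u)]\bigr\| .$$

Only blocks with $|b'-b|\le3$ contribute to the first sum. Their sites are at distance more than $c$ from block $b$, so Theorem 3.1 with $A=A_b$ bounds each term by $Cc^{2d}e^{vt-c}$. Only blocks with $|b'-b|\le R+2$ contribute to the second sum, and each term is at most $2c^d\eta$. Integration over $u\in[0,s]$ gives the claim. ∎

*Proof of Theorem 3.3.* By Theorem 2.2 and Lemma 3.4 with $\eta=0$, the Hermitian generators of $L_b$ and $\tilde L_b$ differ by at most $Ctc^{2d}e^{vt-c}$. The claim follows by integrating the derivative of $\tilde L_b^\dagger L_b$. ∎

## 4. Incomplete propagation

Theorem 3.3 suggests replacing $L_b$ by $\tilde L_b$. To make the error negligible we would need $c\gtrsim t+p$, which is no cheaper than simulating the light cone. We therefore keep $c$ small and compute the effect of the error.

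**Theorem 4.1.** *Let $\tau:=t+(\log p)^{1/d}$. Algorithm 1 below is deterministic and computes $f(t)$ to within $\varepsilon$ in time*

$$\operatorname{poly}(B)\,\exp\Bigl(O\bigl(\tau^d+(\tau^dp)^{d/(d+1)}\bigr)\Bigr).$$

*It reads only data within distance $O(\tau+p)$ of the origin.*

We note three consequences, omitting the factor $\operatorname{poly}(B)$.

1. For fixed $t$, the runtime is $\exp\bigl(O((p\log p)^{d/(d+1)})\bigr)=\varepsilon^{-o(1)}$. In particular, no instances force the runtime $\varepsilon^{-\Theta(t^{d-1})}$ as $\varepsilon\to0$.
2. For every $\alpha>0$, Young's inequality bounds the runtime by $\exp\bigl(O_\alpha(1+t^{d^2})\bigr)\,\varepsilon^{-\alpha}$. The power of $1/\varepsilon$ thus need not grow with $t$.
3. If $t=o((\log n)^{1/d^2})$, then local expectation values at all $n$ sites can be computed to any inverse polynomial accuracy in total time $n^{1+o(1)}$.

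The proof occupies the rest of this section. Section 4.1 bounds the dropped terms, Section 4.2 reduces $f(t)$ to low-order coefficients of a product of local maps, and Section 4.3 computes these coefficients.

**Definition 4.2.** We supplement Definitions 2.1 and 3.2 as follows.

- $c_0$ is a sufficiently large constant depending only on $d$.
- $c$ is an integer between $\max\{c_0,\,4vt,\,(\log p)^{1/d}\}$ and twice this number. Hence $c=\Theta(\tau)$, $t\le c$ and $\log p\le c^d$.
- $D\ge1$ is an integer with $4p/c\le D\le4p/c+2$.
- $\tilde U_k:=\prod_{\kappa(b)\le k}\tilde L_b$, with $\tilde U_0=I$, and $\tilde U:=\tilde U_K$.
- For a block $b$ of colour $k$, the *dropped term* is $E_b:=\tilde U_{k-1}G_b\tilde U_{k-1}^\dagger-H_b$.

### 4.1. Incomplete factorization

The truncated product is the exact propagator of a slightly perturbed local Hamiltonian.

**Theorem 4.3.** *We have*

$$i\tilde U'=\Bigl(H+\sum_bE_b\Bigr)\tilde U .$$

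*Each $E_b(s)$ is Hermitian and has range $2+4K$ about $b$, and $\|E_b(s)\|\le e^{-c/2}$ for $0\le s\le t$.*

*Proof.* The factors of one colour have disjoint supports and range $2$. Conjugation by their product therefore increases the range of an operator by at most $4$, which gives the range of $E_b$.

Disjointness also shows that $P_k:=\prod_{\kappa(b)=k}\tilde L_b$ satisfies $iP_k'=\sum_{\kappa(b)=k}G_bP_k$. Differentiating $\tilde U_k=\tilde U_{k-1}P_k$, we obtain by induction that

$$i\tilde U_k'=\sum_{\kappa(b)\le k}(H_b+E_b)\,\tilde U_k .\tag{4.1}$$

Let $\eta_k$ be the maximum of $\|E_b(s)\|$ over $\kappa(b)\le k$ and $s\in[0,t]$, with $\eta_0=0$. For a block of colour $k$, we have

$$\|E_b\|=\|G_b-\tilde U_{k-1}^\dagger H_b\tilde U_{k-1}\|.$$

By (4.1), Lemma 3.4 applies with $Y=\tilde U_{k-1}$ and $X_{b'}=E_{b'}$. Since $t\le c$ and $vt\le c/4$, it gives

$$\eta_k\le\Gamma\,\bigl(e^{-3c/4}+\eta_{k-1}\bigr),\qquad\Gamma:=Cc^{2d+1}\ge1 .$$

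This recursion has only $K$ steps, so $\eta_K\le K\,\Gamma^Ke^{-3c/4}$. The last quantity is at most $e^{-c/2}$ for $c\ge c_0$. ∎

### 4.2. Expansion in the dropped terms

We set

$$F_b(s):=-\tilde U(s)^\dagger E_b(s)\,\tilde U(s),\qquad\tilde O:=\tilde U(t)^\dagger O\,\tilde U(t).$$

These operators have range $R$ about $b$ and $0$, respectively. They satisfy $\|\tilde O\|\le1$ and $\|F_b(s)\|\le\theta:=e^{-c/2}$. As $t\le c$, we may choose $c_0$ such that

$$4\Delta\theta t\le e^{-c/4}\le\tfrac14 .\tag{4.2}$$

**Theorem 4.4.** *We have $\bigl|f(t)-\sum_{m\le D}\mu_m(F,\tilde O)\bigr|\le\varepsilon/7$.*

*Proof.* By Theorem 4.3, the unitary $W(s):=\tilde U(s)^\dagger e^{-isH}$ satisfies $iW'=FW$. Moreover, $f(t)=\operatorname{Tr}(\rho\,W(t)^\dagger\tilde OW(t))$. Lemma 2.3 and (4.2) bound the tail of the series by

$$\sum_{m>D}\bigl(\tfrac12e^{-c/4}\bigr)^m\le e^{-cD/4}\sum_{j\ge1}8^{-j}\le\varepsilon/7. \qquad ∎$$

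Only the blocks in $\mathcal B:=\{b:|b|\le2RD\}$ enter the retained terms, and we discard all other $F_b$ from now on. The next two lemmas remove the exponentials and the integrals.

**Lemma 4.5.** *In time $\operatorname{poly}(B)\,e^{O(c^d)}$, one can compute a matrix $\hat O$ and matrix polynomials $\hat F_b(s)$, $b\in\mathcal B$, of degree at most $J=O(c^{d+1}+p)$ with the following properties. They have rational coefficients and range $R$ about $0$ and $b$, respectively, and*

$$\sum_{m\le D}\bigl|\mu_m(\hat F,\hat O)-\mu_m(F,\tilde O)\bigr|\le4\varepsilon/9 .$$

*Proof.* In each conjugation defining $F_b$, the factors $\tilde L_{b'}$ which do not meet the current support cancel. Hence $F_b$ is the difference of two products of $O(1)$ operators with range $R$ about $b$. Each of these operators is either $H_b$ or an exponential $e^{\pm isA}$ with $A$ Hermitian and $\|sA\|\le3^dc^{d+1}$. Likewise, $\tilde O$ is a product of $O$ and $O(1)$ such exponentials.

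We replace each exponential by its Taylor polynomial of degree $O(c^{d+1}+p)$. With $\delta:=\varepsilon/4$, this achieves

$$\|\hat F_b(s)-F_b(s)\|\le\delta\theta\quad(0\le s\le t),\qquad\|\hat O-\tilde O\|\le\delta .$$

The matrices have size $e^{O(c^d)}$, and $\operatorname{poly}(c,p)\le e^{O(c^d)}$, which gives the runtime.

Expanding multilinearly and using the remark after Lemma 2.3 together with (4.2), we bound the $m$th error by

$$\bigl((1+\delta)^{m+1}-1\bigr)(2\Delta\theta t)^m\le\delta\,(m+1)\,4^{-m}.$$

These bounds sum to $16\delta/9=4\varepsilon/9$. ∎

For an integer $N\ge1$, we define the linear maps

$$\mathcal K_{k,b}:=\frac{it}{N}\bigl[\hat F_b(kt/N),\,\cdot\,\bigr],\qquad0\le k<N,\quad b\in\mathcal B,$$

and order them first by $k$ and then by $\prec$. With $[z^m]$ denoting the coefficient of $z^m$, we set

$$S_N:=\sum_{m\le D}[z^m]\operatorname{Tr}\Bigl(\rho\prod_{k,b}(1+z\mathcal K_{k,b})\,\hat O\Bigr).\tag{4.3}$$

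**Lemma 4.6.** *There is a polynomial $P$ of degree at most $D(J+1)$ such that $S_N=P(1/N)$ for all $N\ge1$ and*

$$P(0)=\sum_{m\le D}\mu_m(\hat F,\hat O).$$

*Proof.* Fix $m$ and $b_1,\dots,b_m$. Their contribution to (4.3) is a sum over $0\le k_1\le\dots\le k_m<N$, in which $k_j=k_{j+1}$ is allowed only if $b_j\prec b_{j+1}$. The summand is $N^{-m}$ times a polynomial in $k_1/N,\dots,k_m/N$ of degree at most $mJ$.

If $g$ is a polynomial, then $\sum_{k=0}^{r-1}g(k)$ agrees for all integers $r\ge0$ with a polynomial in $r$ of degree at most $\deg g+1$. Applying this $m$ times shows that a monomial of degree $e$ in $k_1,\dots,k_m$ sums to a polynomial in $N$ of degree at most $m+e$. After division by $N^{m+e}$, this is a polynomial in $1/N$ of degree at most $m(J+1)$.

As $N\to\infty$, the sums are Riemann sums for the integrals defining $\mu_m(\hat F,\hat O)$. This identifies $P(0)$. ∎

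### 4.3. Dissection

Enumerating the terms of (4.3) would cost at least $e^{\Omega(D)}$ in general, which for fixed $c$ is a power of $1/\varepsilon$. We avoid this by using that each term crosses one of several separators only a few times.

**Theorem 4.7.** *Let $\mathcal K_1,\dots,\mathcal K_M$ be linear maps on operators, where $\mathcal K_j$ acts only on the blocks within distance $R$ of some $b_j\in\mathcal B$. Let $X$ have range $R$ about $0$. Then the coefficients of $z^0,\dots,z^D$ in*

$$\operatorname{Tr}\Bigl(\rho\prod_{j=1}^M(1+z\mathcal K_j)X\Bigr)$$

*can be computed with $\exp\bigl(O\bigl(D^{d/(d+1)}(c^d+\log(MD))\bigr)\bigr)$ additions and multiplications.*

*Proof.* (Separators.) Let $\ell:=\lceil D^{1/(d+1)}\rceil$. For each *shift* $\sigma\in\{0,\dots,\ell-1\}$, we partition the blocks into the *cells*

$$2R\sigma\,(1,\dots,1)+2R\ell\,w+\{0,\dots,2R\ell-1\}^d,\qquad w\in\mathbb Z^d .$$

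We say that $\sigma$ *cuts* $j$ if the cube of radius $R$ about $b_j$ is not contained in one cell. This happens precisely if, for some coordinate $\beta$ of $b_j$, the interval $(\beta-R,\beta+R]$ contains an integer congruent to $2R\sigma$ modulo $2R\ell$. Such an interval contains exactly one multiple of $2R$. Hence each $j$ is cut by at most $d$ shifts.

(Choice of separator.) We introduce variables $y_0,\dots,y_{\ell-1}$ and set

$$x_j:=z\prod_{\sigma\text{ cuts }j}y_\sigma,\qquad\Pi(z,y):=\operatorname{Tr}\Bigl(\rho\prod_j(1+x_j\mathcal K_j)X\Bigr)\bmod z^{D+1}.$$

It suffices to compute $\Pi$ and set $y=(1,\dots,1)$. Every monomial of $\Pi$ has total degree at most $dD$ in $y$, so it has degree at most $k:=\lfloor dD/\ell\rfloor$ in some $y_\sigma$. Let $\Pi_\sigma$ be the part of $\Pi$ of degree at most $k$ in $y_\sigma$. Then each coefficient of $\Pi$ can be read off from one of $\Pi_0,\dots,\Pi_{\ell-1}$.

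In all polynomials that we shall form, the degree of a monomial in any $y_\sigma$ is at most its degree in $z$. They therefore have at most $(D+1)^{\ell+1}$ coefficients.

(Evaluation.) Fix $\sigma$. Then $\Pi_\sigma$ is the sum, over all sets $T$ of at most $k$ indices cut by $\sigma$, of $\operatorname{Tr}(\rho\prod_j\mathcal M_jX)\bmod z^{D+1}$, where

$$\mathcal M_j=\begin{cases}x_j\mathcal K_j&\text{if }j\in T,\\ 1&\text{if }j\notin T\text{ is cut by }\sigma,\\ 1+x_j\mathcal K_j&\text{if }j\text{ is not cut by }\sigma.\end{cases}$$

There are at most $(M+1)^k$ such sets. Using matrix units, we expand $X$ and each $\mathcal K_j$ with $j\in T$ into $e^{O(c^d)}$ tensor products over blocks. This produces $e^{O((k+1)c^d)}$ terms per set $T$.

In each term, every map in the product is a tensor product over cells, because an uncut $\mathcal K_j$ acts within a single cell. The state $\rho$ is a tensor product too. The trace is therefore a product of $O(D^d)$ traces, one for each relevant cell. Each of these is obtained by multiplying $M$ matrices of size $e^{O(\ell^dc^d)}$ with polynomial entries.

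The logarithm of the total operation count is

$$O\bigl((k+1)(c^d+\log M)+\ell^dc^d+\ell\log(D+1)\bigr).$$

The claim follows because $k+1$, $\ell^d$ and $\ell$ are all $O(D^{d/(d+1)})$. ∎

### 4.4. The algorithm

> **Algorithm 1.** Incomplete propagation
>
> 1. Choose $c$ and $D$ as in Definition 4.2.
> 2. Compute $\hat O$ and $\hat F_b$, $b\in\mathcal B$, by Lemma 4.5.
> 3. For $N=1,\dots,D(J+1)+1$, compute $S_N$ by Theorem 4.7.
> 4. Interpolate the points $(1/N,S_N)$ exactly and return the value at $0$.

*Proof of Theorem 4.1.* By Theorem 4.4 and Lemmas 4.5 and 4.6, the error is at most $\varepsilon/7+4\varepsilon/9<\varepsilon$. All data used lie within distance $O(cD)=O(\tau+p)$ of the origin.

In step 3, we have $M\le N|\mathcal B|=\operatorname{poly}(c,p)$ and hence $\log(MD)=O(c^d)$. Since $D=O(1+p/c)$, the number of arithmetic operations is

$$\exp\bigl(O(c^dD^{d/(d+1)})\bigr)=\exp\bigl(O\bigl(c^d+(c^dp)^{d/(d+1)}\bigr)\bigr).$$

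It remains to bound the cost of exact arithmetic. The algorithm reads $\operatorname{poly}(c,p)$ numbers, which have a common denominator of $\operatorname{poly}(c,p,B)$ bits. Every intermediate result is a sum of at most $e^{\operatorname{poly}(c,p)}$ products of $\operatorname{poly}(c,p)$ factors. Each factor is an input number, a power of $i$, or a quotient of integers of size $\operatorname{poly}(c,p)$. All numbers thus have $\operatorname{poly}(c,p,B)$ bits, and the overhead fits within the stated bound. ∎

**Remark 4.8** (fermions). Theorem 4.1 also holds for lattice fermions with even $h_x$, $O$ and $\rho_x$, and hence for the Hubbard model. Even operators with disjoint supports commute, and Theorem 3.1 remains valid [NSY18]. Only the evaluation step of Theorem 4.7 changes.

For each shift, we use a Jordan–Wigner representation which lists the modes cell by cell and site by site. Then $\rho$ is a tensor product, and an uncut $\hat F_b$ acts on one cell. A cut $\hat F_b$, like $\hat O$, is a sum of $e^{O(c^d)}$ Majorana monomials. Each monomial is a tensor product over cells, which is all that the evaluation requires.

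## 5. Lower bound

The exponential time hypothesis (ETH) implies that 3-SAT formulas with $m$ clauses cannot be decided in time $2^{o(m)}$ [IPZ01]. By its quantum version we mean the same statement for bounded-error quantum algorithms.

**Theorem 5.1.** *For every $d\ge1$, there are a local dimension $q$, a translation-invariant nearest-neighbour interaction and a single-site projector $O$ with the following property. Let $\gamma<d/(d+1)$, and suppose that an algorithm computes $f(1)$ to within $\varepsilon$, for all boxes $\Lambda$ and product states $\rho$, in time $\operatorname{poly}(n,B)\exp(O(p^\gamma))$. Then 3-SAT can be decided in time $2^{o(m)}$ in the same model of computation, whether deterministic, randomized or quantum.*

We first record how fast a formula can be checked in $d$ dimensions.

**Lemma 5.2.** *There is a deterministic single-head Turing machine with a $d$-dimensional tape, and a polynomial-time layout of 3-CNF formulas with one designated tape cell per variable, such that the following holds. For every assignment written into these cells, the machine halts at the origin within $T=m^{1+1/d}(\log m)^{O(1)}$ steps, and it accepts if and only if the assignment satisfies the formula.*

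*Proof.* We arrange marked cubes of side $O(\log m)$ in an array with $O(m^{1/d})$ cubes per side, and label each cube with its array coordinates. Each of the at most $3m$ variables receives a cube holding its value. Each clause receives a cube holding the signs and coordinates of its variables.

On a separate track, the machine carries a register of $O(\log m)$ symbols. Comparing the register with the current cube, or moving it to an adjacent cube, takes $(\log m)^{O(1)}$ steps. A trip to prescribed coordinates therefore takes $m^{1/d}(\log m)^{O(1)}$ steps. Each clause is checked with $O(1)$ trips, and a final trip returns to the origin. ∎

*Proof of Theorem 5.1.* (Construction.) A basis state of one site consists of a tape symbol together with either a machine state or the label "no head". Let $\mathcal T_x$ be the operator which performs one transition if the head is at $x$ and the target cell has no head, and which is zero otherwise. It is a sum of nearest-neighbour terms.

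We take a box $\Lambda$ of polynomial size containing all cells that the machine visits, omit the transitions leaving it, and set $h_x:=\lambda(\mathcal T_x+\mathcal T_x^\dagger)$. Let $\Delta_0$ be one plus the number of transition rules. We choose the rational constant $\lambda\in(0,1]$ such that $\|h_x\|\le1$ and $\lambda^2\Delta_0\le\frac13$.

The observable $O$ projects onto the states in which the head is at the origin and accepting. The state $\rho$ describes the initial configuration, with each variable cell in the uniform mixture of its two values. This is a product state, and $f(1)$ is the average over all assignments of the probability of observing $O$.

(Dynamics.) Consider the graph which joins each single-head configuration to its successor. Its degrees are at most $\Delta_0$, and each vertex has at most one successor. The component of an initial configuration $a$ is therefore a tree whose only halting vertex is the final configuration $a^*$ of the run. On the span of this component, $H$ is $\lambda$ times the adjacency matrix.

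If the run rejects, $O$ vanishes on this span. Suppose instead that it accepts after $r\le T$ steps. A walk from $a$ to $a^*$ in the tree has length $r+2j$, where $j$ is the number of steps directed away from $a^*$. There is one walk with $j=0$, and there are at most $\binom{r+2j}{j}\Delta_0^j$ walks in general. Expanding the exponential gives

$$\bigl|\langle a^*|e^{-iH}|a\rangle\bigr|\ge\frac{\lambda^r}{r!}\Bigl(1-\sum_{j\ge1}\frac{(\lambda^2\Delta_0)^j\,r!}{j!\,(r+j)!}\Bigr)\ge\frac{\lambda^r}{r!}\bigl(2-e^{1/3}\bigr)\ge\frac{\lambda^T}{2\,T!}.$$

(Reduction.) Thus $f(1)=0$ if the formula is unsatisfiable, and otherwise

$$f(1)\ge2^{-3m}\Bigl(\frac{\lambda^T}{2\,T!}\Bigr)^2 .$$

One evaluation with $p=O(m+T\log T)=m^{1+1/d}(\log m)^{O(1)}$ distinguishes the two cases. For $\gamma<d/(d+1)$, we have $p^\gamma=o(m)$. ∎

## 6. Conclusion

At any fixed time, local expectation values of a finite-range quantum system on $\mathbb Z^d$ can be computed classically in time $\exp\bigl(p^{d/(d+1)+o(1)}\bigr)$, where $p=\log(1/\varepsilon)$. Under ETH, the exponent cannot be lowered. Under its quantum version, quantum computers cannot lower it either. As $\varepsilon\to0$ at fixed time, the classical algorithm is also faster than any scheme which spends order $1/\varepsilon$ or more operations on sampling or amplitude estimation.

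These results have limitations. Our upper and lower bounds differ by polylogarithmic factors in the exponent, and the lower bound uses a large, though constant, local dimension. The constants in Algorithm 1 are far too large for practical use, and we have not implemented it.

We have also not shown that the joint dependence on $t$ and $\varepsilon$ is optimal. The term $t^d$ is the light-cone volume, and our results are compatible with an exponential quantum advantage in $t$. The natural next question is whether the runtime $e^{O(t^d)}\operatorname{poly}(1/\varepsilon)$ can be achieved in every dimension.

## References

- [AKLV13] I. Arad, A. Kitaev, Z. Landau, U. Vazirani, *An area law and sub-exponential algorithm for 1D systems*, arXiv:1301.1162.
- [Bak94] B. S. Baker, *Approximation algorithms for NP-complete problems on planar graphs*, J. ACM 41 (1994).
- [BHMT02] G. Brassard, P. Høyer, M. Mosca, A. Tapp, *Quantum amplitude amplification and estimation*, Contemp. Math. 305 (2002).
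- [Ett20] S. Etter, *Incomplete selected inversion for linear-scaling electronic structure calculations*, arXiv:2001.06211.
- [Fey85] R. P. Feynman, *Quantum mechanical computers*, Optics News 11 (1985).
- [HHKL18] J. Haah, M. B. Hastings, R. Kothari, G. H. Low, *Quantum algorithm for simulating real time evolution of lattice Hamiltonians*, FOCS 2018.
- [HM85] D. S. Hochbaum, W. Maass, *Approximation schemes for covering and packing problems in image processing and VLSI*, J. ACM 32 (1985).
- [IPZ01] R. Impagliazzo, R. Paturi, F. Zane, *Which problems have strongly exponential complexity?*, J. Comput. System Sci. 63 (2001).
- [KAA21] T. Kuwahara, Á. M. Alhambra, A. Anshu, *Improved thermal area law and quasilinear time algorithm for quantum Gibbs states*, Phys. Rev. X 11 (2021).
- [LKW19] G. H. Low, V. Kliuchnikov, N. Wiebe, *Well-conditioned multiproduct Hamiltonian simulation*, arXiv:1907.11679.
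- [LR72] E. H. Lieb, D. W. Robinson, *The finite group velocity of quantum spin systems*, Comm. Math. Phys. 28 (1972).
- [MYLZ25] B. T. McDonough, C. Yin, A. Lucas, C. Zhang, *Lieb–Robinson bounds with exponential-in-volume tails*, PRX Quantum 6 (2025).
- [NS06] B. Nachtergaele, R. Sims, *Lieb–Robinson bounds and the exponential clustering theorem*, Comm. Math. Phys. 265 (2006).
- [NSY18] B. Nachtergaele, R. Sims, A. Young, *Lieb–Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems*, Contemp. Math. 717 (2018).
- [Osb06] T. J. Osborne, *Efficient approximation of the dynamics of one-dimensional quantum spin systems*, Phys. Rev. Lett. 97 (2006).
- [PHOW20] T. Peng, A. W. Harrow, M. Ozols, X. Wu, *Simulating large quantum circuits on a small quantum computer*, Phys. Rev. Lett. 125 (2020).
- [TFC24] R. Trivedi, A. Franco Rubio, J. I. Cirac, *Quantum advantage and stability to errors in analogue quantum simulators*, Nat. Commun. 15 (2024).
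- [WA23] D. S. Wild, Á. M. Alhambra, *Classical simulation of short-time quantum dynamics*, PRX Quantum 4 (2023).
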